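\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Sol{\mathbb{S}}
\newcommand\ii{\mathrm{i}}
\newcommand\one{\mathbf{1}}
\newcommand\X{\mathbf{X}}
\newcommand\cT{\mathcal{T}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cD{\mathcal{D}}
\newcommand\cU{\mathcal{U}}
\newcommand\tr{\operatorname{tr}}
\newcommand\qt{\operatorname{qt}}
\newcommand\ep{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
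\numberwithin{equation}{section}

\begin{document}

\title{The hypotrochoidic law for random regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $d\ge2$ and $k\ge3$, and consider a random digraph made of directed $k$-cycles, with $d$ cycles through each vertex. We prove that the empirical spectral distribution of its adjacency matrix converges to an explicit density which fills a hypotrochoid. This confirms a prediction of Boll\'e, Metz and Neri, and establishes the hypotrochoidic law of Aceituno, Rogers and Schomerus for regular digraphs.
\end{abstract}

\maketitle

\section{Introduction}

To an $n\times n$ matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_n$ one attaches its empirical spectral distribution (ESD)
$$\mu_A:=\frac1n\sum_{j=1}^n\delta_{\lambda_j}.$$
Two classical theorems describe $\mu_A$ for large non-Hermitian random matrices. When the entries are i.i.d.\ with finite variance, the rescaled ESD becomes uniform on a disk \cite{TV}. When the $(x,y)$ entry is correlated with the $(y,x)$ entry, the disk turns into an ellipse \cite{Gir,Na,NO}. In the language of graphs, the ellipse records the presence of directed cycles of length two. This paper concerns the effect of longer cycles.

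Consider first digraphs with few short cycles. The adjacency matrix of a random $d$-regular digraph obeys the circular law when $d$ grows with $n$ \cite{Co,LLTTY}. Bounded degrees are harder, since each row then carries very little randomness. Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that a limit exists for independent entries and bounded average degree. The regular case, conjectured in \cite{BC}, was settled recently.

\begin{theorem}[He and Huang \cite{HH}]\label{thm:HH}
For fixed $d\ge2$, the ESD of a uniformly random $d$-regular digraph converges weakly in probability to the measure with density $\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}$ on the disk $|z|<\sqrt d$.
\end{theorem}

At the other extreme are the directed Husimi graphs, in which every arc lies on a short cycle. We use the following configuration model.

\begin{definition}[The $(d,k)$-cycle digraph]
Let $d\ge2$ and $k\ge3$, and suppose that $k$ divides $dn$. The elements of $\cH:=[n]\times[d]$ are called \emph{half-edges}, and for $e=(x,j)\in\cH$ we put $e^0:=x$. Let $\sigma$ be uniform among the permutations of $\cH$ all of whose cycles have length $k$. Put $e^+:=(\sigma e)^0$ and $e^-:=(\sigma^{-1}e)^0$. The \emph{$(d,k)$-cycle digraph} has vertex set $[n]$ and one arc $e^0\to e^+$ for each $e\in\cH$. Its adjacency matrix is denoted by $A_n$.
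\end{definition}

Let $R>1$ be the solution of $(d-1)\sum_{l=1}^{k-1}R^{-2l}=1$, and set
$$\Psi(\alpha):=\alpha+(d-1)\alpha^{1-k}.$$
The curve $\{\Psi(\alpha):|\alpha|=R\}$ is a hypotrochoid. It is a Jordan curve (see Section \ref{sec:limit}), and we write $\cD$ for the open region that it encloses.

Metz, Neri and Boll\'e \cite{MNB} applied the cavity method to regular Husimi graphs and solved the resulting equations for particular cycle lengths. In \cite{BMN} they identified the boundary of the spectrum as a hypotrochoid for all $k$, while pointing out that convergence to the cavity prediction was unproved for directed graphs. Aceituno, Rogers and Schomerus \cite{ARS} derived curves of the same type for other ensembles with cyclic correlations, and proposed the \emph{hypotrochoidic law} as the higher-order form of the elliptic law. For regular digraphs the prediction reads as follows.

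\begin{conjecture}[\cite{BMN,ARS}]\label{conj}
The ESD of $A_n$ converges to a measure whose support is $\overline{\cD}$.
\end{conjecture}

To our knowledge, this was not known for any $d\ge2$ and $k\ge3$. We prove it for all of them, and we also find the density. Let $\omega:=e^{2\pi\ii/k}$, and let $\Pi$ be the interior of the polygon with vertices $d\omega^j$. For $z\in\Pi$ define
\begin{equation}\label{eq:W}
W(z):=\min\Big\{-\frac1k\sum_{j=1}^k\log x_j:\ x_j>0,\ \sum_jx_j=d,\ \sum_jx_j\omega^j=z\Big\}.
\end{equation}

\begin{theorem}[Hypotrochoidic law]\label{thm:main}
Fix $d\ge2$ and $k\ge3$. Then $\overline\cD\subset\Pi$, and $\mu_{A_n}$ converges weakly in probability to the probability measure $\mu_{d,k}$ with density
$$\rho(z):=\frac{d}{4\pi}\Delta W(z)-\frac{d^2}{\pi(d^2-|z|^2)^2}\qquad(z\in\cD)$$
and $\rho=0$ outside $\cD$. The support of $\mu_{d,k}$ is exactly $\overline\cD$.
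\end{theorem}

For triangles the constraints in \eqref{eq:W} determine the $x_j$, and the density on $\cD$ is
$$\rho(z)=\frac d{3\pi}\sum_{j=1}^3\frac1{(d+2\Re(\omega^jz))^2}-\frac{d^2}{\pi(d^2-|z|^2)^2}.$$

\begin{remark}
Convergence in probability survives conditioning on any event whose probability is bounded below. As usual for configuration models, one may therefore require that no cycle repeat a vertex and that no two cycles share two vertices. The theorem does not exclude $o(n)$ eigenvalues away from $\overline\cD$, and indeed $d$ is always an eigenvalue. We make no claim about the dense or irregular ensembles of \cite{ARS}.
\end{remark}

Most of the work goes into a polynomial lower bound for the least singular value $s_n$ at a dense set of shifts.

\begin{theorem}[Bound on the least singular value]\label{thm:lsv}
For every $z\in\Q(\ii)\setminus\Z[\ii]$ there is $C=C(d,k,z)$ such that
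$$\P\big(s_n(A_n-zI)\le n^{-C}\big)=o(1).$$
\end{theorem}

For uniform regular digraphs, \cite{HH} proves such an estimate with $e^{-cn}$ in place of $n^{-C}$. Several devices that we use appear there: Gaussian rational shifts, reversal of switchings, small-set expansion, an entropy count which rules out atoms in a limiting null vector, and the use of \cite{CGTV} for intermediate singular values. The switchings of \cite{HH} exchange two columns, and in our model this would destroy the cycles. We have to move rows and columns together. The same feature arises for symmetric and elliptic matrices \cite{CTV,NO}, where it is handled by decoupling, and we also decouple. We then need to know the \emph{joint} law of left and right null vectors along a cycle. The main new point is that this law is asymptotically absolutely continuous with respect to a product measure, and gives no mass to any algebraic hypersurface.

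\subsection{Overview and outline}
Section \ref{sec:lsv} reduces Theorem \ref{thm:lsv} to an anti-concentration theorem for null vectors. That theorem is proved in Section \ref{sec:anti}, after a counting step in Section \ref{sec:count} and an inverse step in Section \ref{sec:inverse}. Section \ref{sec:limit} computes the limiting measure and can be read on its own. Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}, with one auxiliary estimate left to the appendix.

\subsection{Notation}
Throughout, $n\to\infty$ subject to $k\mid dn$. Constants $C,c$ and implied constants may depend on $d,k,z$ and on other fixed parameters, and may change from line to line. We write $\|\cdot\|$ for Euclidean and operator norms, and $s_1\ge s_2\ge\cdots$ for singular values. For a polynomial $Q$, $\|Q\|$ is the Euclidean norm of its coefficient vector. The coordinate vectors are $\one_x$, and $V(x)$ is row $x$ of a matrix $V$. Shannon entropy and mutual information are denoted by $H$ and $I(\cdot\,;\cdot)$.

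The \emph{incidence graph} $\cI$ is the bipartite multigraph whose nodes are the vertices in $[n]$ and the cycles of $\sigma$. Each half-edge $e$ joins $e^0$ to the cycle containing $e$.

\section{The least singular value: reduction to anti-concentration}\label{sec:lsv}

In Sections \ref{sec:lsv}--\ref{sec:anti} we fix $z\in\Q(\ii)\setminus\Z[\ii]$ and put $M:=A_n-zI$. Then $\|M\|\le L:=d+|z|$, and
\begin{equation}\label{eq:rows}
(Mv)(x)=\sum_{e:\,e^0=x}v(e^+)-zv(x),\qquad (M^Tu)(x)=\sum_{e:\,e^0=x}u(e^-)-zu(x).
\end{equation}
The eigenvalues of $A_n$ are algebraic integers and $z$ is not, so $G:=M^{-1}$ always exists.

\subsection{Statements about null vectors}
Call a half-edge \emph{tree-like} if the ball of radius $\log\log n$ in $\cI$ around its cycle is a tree. Call a tuple $(e_1,\dots,e_m)$ \emph{scattered} if its members are tree-like and their balls are disjoint. For such a tuple, $E$ denotes the set of the $km$ vertices on the $m$ cycles. We allow $m=0$, in which case $E=\emptyset$.

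In Section \ref{sec:count} we choose a constant $\ep_0\in(0,1/2)$ and a set $\cT_n$ of permutations with $\P(\sigma\in\cT_n)\to1$. If $\sigma\in\cT_n$, all but at most $\sqrt n$ half-edges are tree-like, so for fixed $m$ a proportion $1-o(1)$ of all $m$-tuples are scattered. For $v\in\C^n$, let $\qt(v)$ be the $\lceil\ep_0n\rceil$-th largest of the numbers $|v(x)|$.

\begin{lemma}[Spreading]\label{lem:spread}
For each $m\ge0$ there is $C$ such that, for large $n$, every $\sigma\in\cT_n$, every scattered $m$-tuple and every $v\in\C^n$,
$$\|v\|\le n^C\Big(\qt(v)+\max_{x\notin E}|(Mv)(x)|\Big).$$
The same holds for $M^T$.
\end{lemma}

Given a scattered tuple, let $V$ and $U$ be $n\times km$ matrices whose columns are orthonormal bases of $\operatorname{span}\{G\one_x:x\in E\}$ and $\operatorname{span}\{G^T\one_x:x\in E\}$, respectively. The columns are right and left null vectors of $M$ away from $E$. For $f\in\cH$ put
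$$\xi(f):=\big(V(f^0),V(f^+),U(f^0),U(f^-)\big)\in\C^{4km}.$$
Note that $\|\xi(f)\|\le2$.

\begin{theorem}[Anti-concentration]\label{thm:anti}
For all $m,D\ge1$ there is $C$ such that
$$\P_f\big(|Q(\xi(f))|\le n^{-C}\|Q\|\big)=o(1)$$
when $f$ is uniform in $\cH$. The estimate is uniform over $\sigma\in\cT_n$, scattered $m$-tuples, choices of $V,U$, and nonzero polynomials $Q$ of degree at most $D$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:lsv}}
Let $\sigma'$ be the conjugate of $\sigma$ by the transposition of two half-edges $e,f$, and let $M'$ be the corresponding matrix. Put $b^\ast:=\one_{e^\ast}-\one_{f^\ast}$ for $\ast\in\{0,+,-\}$. If $e$ and $f$ lie in different cycles, inspection of the four affected arcs gives
$$M'=M-b^0(b^+)^T-b^-(b^0)^T.$$
Hence, for such $e,f$,
\begin{equation}\label{eq:ratio}
\det M'/\det M=\det N(e,f),
\end{equation}
where for arbitrary $e,f$ we define
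\begin{align*}
N(e,f)&:=I_2-K(e,e)-K(f,f)+K(e,f)+K(f,e),\\
K(e,f)&:=\begin{pmatrix}G(e^+,f^0)&G(e^+,f^-)\\ G(e^0,f^0)&G(e^0,f^-)\end{pmatrix}.
\end{align*}
If $e_a$ belongs to a fixed scattered tuple, then $K(f,e_a)$ is a linear function of $(V(f^0),V(f^+))$, and $K(e_a,f)$ is a linear function of $(U(f^0),U(f^-))$. We have no such description of $K(f,f)$, and will eliminate it by using several copies of $e$.

In the first two steps $\sigma\in\cT_n$ is fixed, and $e,f,e_1,e_2,\dots$ are independent uniform half-edges.

\medskip\noindent\textbf{Step 1: $s_2(N(e,f))\ge n^{-C}$ with probability $1-o(1)$.}
The set
$$\mathcal Z:=\{(B+Z_1,\dots,B+Z_5):\ B,Z_a\in\C^{2\times2},\ \det Z_a=0\}\subset\C^{20}$$
is a polynomial image of a variety of dimension $4+15=19$. So some fixed nonzero polynomial $Q_0$ vanishes on $\mathcal Z$. Fix a scattered tuple $(e_1,\dots,e_5)$. There is an affine map $\Phi$ with
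$$\big(N(e_a,f)+K(f,f)\big)_{a\le5}=\Phi(\xi(f))\qquad(f\in\cH).$$
Its linear part has a right inverse of norm at most $L$. To see this, let $Y$ be the $n\times10$ matrix with the orthonormal columns $\one_{e_a^0},\one_{e_a^-}$, and write $GY=VT$. The twenty entries of the matrices $K(f,e_a)$ are those of $V(f^0)T$ and $V(f^+)T$, and $\|Tw\|=\|GYw\|\ge\|w\|/L$ for all $w$.

In particular $Q:=Q_0\circ\Phi$ is nonzero. Suppose that $s_2(N(e_a,f))\le\ep\le1$ for all $a\le5$. Then $\Phi(\xi(f))$ is within $O(\ep)$ of $\mathcal Z$. Hence $\xi(f)$ is within $O(\ep)$ of a zero of $Q$, and $|Q(\xi(f))|=O(\ep\|Q\|)$. Take $\ep=n^{-C}$ with $C$ large. By Jensen's inequality and Theorem \ref{thm:anti},
$$\P\big(s_2(N(e,f))\le\ep\big)^5\le\P\big(s_2(N(e_a,f))\le\ep\text{ for all }a\le5\big)=o(1).$$

\medskip\noindent\textbf{Step 2: $s_1(N(e,f))\ge n^{-C}\|G\|$ with probability $1-o(1)$.}
Take a unit vector $v$ with $\|Mv\|=1/\|G\|$. Some vertex $x$ with $|v(x)|\ge\qt(v)$ carries a tree-like half-edge. Put $u:=G^T\one_x$. Then $|v(x)|=|u^TMv|\le\|u\|/\|G\|$ and $1\le L\|u\|$. Lemma \ref{lem:spread} with $m=0$ therefore gives $\|u\|\ge n^{-C}\|G\|$.

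Apply Theorem \ref{thm:anti} with $m=1$ and the tree-like half-edge at $x$. For every $t\in\C$, the quantity $u(f^0)-t$ is an affine polynomial in $\xi(f)$ of norm at least $\|u\|$. It follows that, with probability $1-o(1)$, the pair $(e_1,e_2)$ is scattered and
$$\|G(\one_{e_1^0}-\one_{e_2^0})\|\ge|u(e_1^0)-u(e_2^0)|\ge n^{-C}\|G\|.$$
Now apply Theorem \ref{thm:anti} to such a pair. The $(2,1)$ entry of $N(e_1,f)-N(e_2,f)$ is an affine polynomial in $\xi(f)$, and the vector of coefficients of $V(f^0)$ has norm $\|G(\one_{e_1^0}-\one_{e_2^0})\|$. Thus for $\ep=n^{-C}\|G\|$ with a larger $C$,
$$\P\big(s_1(N(e,f))\le\ep\big)^2\le\P\big(\|N(e_1,f)-N(e_2,f)\|\le2\ep\big)=o(1).$$

\medskip\noindent\textbf{Step 3: reversal.}
Let $\sigma$ be random again. By \eqref{eq:ratio} and the first two steps,
$$|\det M'/\det M|\ge n^{-C}\|M^{-1}\|$$
with probability $1-o(1)$. The map $(\sigma,e,f)\mapsto(\sigma',e,f)$ is a measure-preserving involution. So, with probability $1-o(1)$, we also have $|\det M/\det M'|\ge n^{-C}\|M'^{-1}\|\ge n^{-C}/L$. The product of these inequalities gives $\|M^{-1}\|\le Ln^{2C}$. \qed

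\section{Random digraph: the counting step}\label{sec:count}

Let $X$ be a function on $[n]$. Choose a uniform vertex $o$, and list its half-edges $e_1,\dots,e_d$ in a uniformly random order. The \emph{star} of $X$ is the random array
$$X_{j,t}:=X\big((\sigma^te_j)^0\big),\qquad j\in[d],\ t\in\Z/k\Z.$$
Its rows $\X_j:=(X_{j,t})_t$ are exchangeable and share the entry $X_{j,0}=X(o)$. The law of each row is invariant under the rotation $t\mapsto t+1$. For a finite-valued array of this shape put
$$F:=H(\X_1,\dots,\X_d)-d\Big(1-\frac1k\Big)H(\X_1).$$
Property (T1) below is an entropy inequality of the kind introduced by Bowen \cite{Bow} and by Backhausz and Szegedy \cite{BS1}. The latter applied such inequalities to eigenvectors of undirected graphs in \cite{BS2}.

The \emph{list} of a vertex $x$ consists of $x$ and the $d$ vertices $e^+$ with $e^0=x$, counted with multiplicity. We call $x$ a \emph{witness} for $S\subset[n]$ if exactly one entry of its list lies in $S$.

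\begin{lemma}\label{lem:typical}
There is $\ep_0\in(0,1/2)$ such that the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(T1)] The star of every function with at most $\log n$ values satisfies $F\ge-n^{-1/2}$.
\item[(T2)] Every $S\subset[n]$ with $|S|\le\ep_0n$ has at least $|S|/(2k)$ witnesses, and the same is true for $\sigma^{-1}$.
\item[(T3)] At most $\sqrt n$ half-edges are not tree-like.
\end{enumerate}
\end{lemma}

We let $\cT_n$ be the set of $\sigma$ with these three properties.

\begin{proof}
(T1) Fix an alphabet $\mathcal A$ of size $q=\lfloor\log n\rfloor$. A function $X:[n]\to\mathcal A$ induces the labelling $c(e):=(X((\sigma^te)^0))_t\in\mathcal A^k$ of $\cH$. This labelling is \emph{compatible} with $\sigma$, meaning that $c(\sigma e)$ is always the rotation of $c(e)$. We take a union bound over all labellings $c$.

The law $\pi$ of $(c(e_1),\dots,c(e_d))$ depends only on $c$, and has at most $(n+1)^{q^{kd}}$ possible values. Suppose that the vertices receive independent $d$-tuples of labels with law $\pi$. Since $\pi$ is symmetric, each labelling which produces $\pi$ has probability $e^{-nH(\pi)}$. So there are at most $e^{nH(\pi)}$ such labellings.

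The marginal $\pi_1$ is the empirical law of $c$. By conjugation invariance, the probability that $\sigma$ is compatible with $c$ equals the proportion of labellings with empirical law $\pi_1$ that are compatible with a fixed $\sigma_0$. There are at least $(dn+1)^{-q^k}e^{dnH(\pi_1)}$ labellings with this empirical law. If any is compatible, then $\pi_1$ is rotation invariant. A compatible labelling is determined by the labels of one representative from each cycle of $\sigma_0$, and this list of labels has probability $e^{-dnH(\pi_1)/k}$ under independent sampling from $\pi_1$. So at most $e^{dnH(\pi_1)/k}$ labellings are compatible.

Altogether, a given $\pi$ occurs with probability at most $(dn+1)^{q^k}e^{nF}$. Hence (T1) fails with probability at most $\exp((\log n)^{O(1)}-\sqrt n)$.

(T2) Put $\ep_1:=1/(16dk)$. Generate $\sigma$ by placing the half-edges uniformly in the $dn$ positions of $dn/k$ labelled cycles. For $ks\le dn$, the probability that some $s$ nodes of $\cI$ span more than $(1+\ep_1)s$ edges is at most
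$$\binom{2dn}{s}2^{ds}\Big(\frac{ks}{dn}\Big)^{(1+\ep_1)s}\le\big(C(s/n)^{\ep_1}\big)^s.$$
For small $\ep_0$ the sum over $1\le s\le4d\ep_0n$ is $o(1)$. Assume that there is no such set of nodes.

Given $S$, consider the subgraph of $\cI$ formed by the half-edges $e$ with $e^0\in S$ or $e^+\in S$. It has at most $4d|S|$ nodes. Suppose that $S$ has $w_1$ witnesses outside $S$ and $w_2$ inside. Every cycle node of the subgraph has degree at least $2$, and every vertex node of degree $1$ is a witness outside $S$. If $x\in S$ is not a witness, then $e^+\in S$ for some $e$ with $e^0=x$. The three distinct half-edges $\sigma^{-1}e,e,\sigma e$ then belong to the subgraph. So at least $(|S|-w_2)/k$ cycle nodes have degree at least $3$. Summing over the nodes,
$$\frac{|S|-w_2}{k}-w_1\le\sum(\deg-2)\le2\ep_1\cdot4d|S|=\frac{|S|}{2k}.$$
This gives $w_1+w_2\ge|S|/(2k)$. The permutation $\sigma^{-1}$ has the same incidence graph.

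(T3) Exploring one ball reveals $(\log n)^{O(1)}$ half-edges, so the ball fails to be a tree with probability $(\log n)^{O(1)}/n$. Now apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spread}]
We first show that every nonempty $S$ with $|S|\le\ep_0n$ has at least $c|S|$ witnesses outside $E$. If $|S|\ge4k|E|$ this follows from (T2). Otherwise $|S|$ is bounded, and one such witness suffices.

By (T2) there is a witness. Suppose that it lies in $E$, say on the cycle of $e_a$, and measure distances in $\cI$ from that cycle. Then $S$ has a vertex at distance at most $3$. Since $|S|$ is bounded, some $x\in S$ lies at a bounded distance $r$ such that $S$ has no vertex at distance $r+2$ or $r+4$. Choose a half-edge $e$ at $x$ leading away from the root, and let $y:=e^-$. The list of $y$ consists of $x$, of $y$ itself at distance $r+2$, and of $d-1$ vertices at distance $r+4$. Hence $y$ is a witness, and $y\notin E$.

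Now let $\|v\|_\infty=1$ and $\lambda:=\min(1,|z|)/(2L)$, and put $S_j:=\{x:|v(x)|\ge\lambda^j\}$. Choose $J=O(\log n)$ with $(1+c/(d+1))^J>n$. We may assume that $|(Mv)(x)|<\lambda^{J+1}$ for all $x\notin E$, since otherwise there is nothing to prove.

Let $j\le J$, and let $x\notin E$ be a witness for $S_j$. One term of $(Mv)(x)$ in \eqref{eq:rows} has modulus at least $2L\lambda^{j+1}$, so the list of $x$ must also contain a vertex of $S_{j+1}\setminus S_j$. Each vertex occurs in at most $d+1$ lists. Therefore $|S_{j+1}|\ge(1+c/(d+1))|S_j|$ as long as $|S_j|\le\ep_0n$. It follows that $\qt(v)\ge\lambda^J\ge n^{-C}$. For $M^T$, use $\sigma^{-1}$.
\end{proof}

\section{Limits of null vectors: the inverse step}\label{sec:inverse}

We now study limits of stars of null vectors, and show that concentration forces them to vanish. These stars are not yet known to be tight, so we embed $\C$ in a compact group. Put $\Lambda:=\Z[\ii]$ and
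$$\Sol:=\{(x_l)_{l\ge1}:\ x_l\in\C/\Lambda,\ l'x_{ll'}=x_l\text{ for all }l,l'\ge1\}.$$
This is a compact metrizable $\Lambda$-module. Multiplication by $l'$ has the continuous inverse $(x_l)\mapsto(x_{ll'})$, so $\Sol$ is a vector space over $\Q(\ii)$. The map $\iota(v):=(v/l\bmod\Lambda)_l$ is a continuous $\Q(\ii)$-linear injection of $\C$ into $\Sol$.

\begin{definition}
Let $\mathbb K$ be $\C$ or $\Sol$. A \emph{null star} of width $m$ is a random array $X_{j,t}=(v_{j,t},u_{j,t})\in\mathbb K^m\times\mathbb K^m$, with $j\in[d]$ and $t\in\Z/k\Z$, such that:
\begin{enumerate}[(a)]
\item the rows are exchangeable, have a rotation invariant law, and share the entry $X_{j,0}=:(v_0,u_0)$;
\item the array $(\phi(X_{j,t}))$ has $F\ge0$ for every Borel map $\phi$ with finite range;
\item $\sum_jv_{j,1}=zv_0$ and $\sum_ju_{j,-1}=zu_0$ almost surely.
\end{enumerate}
\end{definition}

The definition is symmetric under exchanging $v$ with $u$ and $t$ with $-t$. Applying $\iota$ turns a null star over $\C$ into one over $\Sol$.

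Suppose that $\sigma_n\in\cT_n$, and that $v_n,u_n:[n]\to\mathbb K^m$ satisfy $Mv_n=0$ and $M^Tu_n=0$ at all but $o(n)$ vertices. Then \emph{every weak limit of the stars of $(v_n,u_n)$ is a null star}. Indeed, (a) and (c) pass to the limit. Property (b) follows from (T1) when $\phi$ is continuous almost everywhere for the law of $(v_0,u_0)$. Every other $\phi$ is a limit in probability of such maps with the same range, and $F$ is continuous on laws over a fixed finite alphabet.

The next lemma is the heart of the proof. It depends on $k\ge3$: for $k=2$ the matrix $M$ is symmetric, and one could take $u=v$.

\begin{lemma}[Near independence]\label{lem:indep}
In a null star, each of the tuples
$$(v_0,v_{1,1},u_0,u_{1,-1})\qquad\text{and}\qquad(v_0,v_{2,1},\dots,v_{d,1})$$
has a law which is absolutely continuous with respect to the product of its marginals. If $m=1$, $u=0$ and the law of $v_0$ is purely atomic, then the members of the second tuple are independent.
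\end{lemma}

\begin{proof}
We may assume that $\mathbb K=\Sol$. Write $z=a/b$ with $a,b\in\Lambda$.

\textbf{Discretization.} Let $\chi:\Sol\to\C/\Lambda$ be $\Lambda$-linear, and let $p$ be a prime which does not divide $|ab|^2$. In $\C/p\Lambda$ write
$$p\chi(x)=\hat x+\{x\},\qquad\hat x\in\Lambda/p\Lambda,\quad\{x\}\in[0,1)+\ii[0,1),$$
and apply this coordinatewise. For the choices of $\chi$ made below, $\hat x$ agrees almost surely with a Borel function of $x$. By (c),
$$a\hat v_0-b\sum_j\hat v_{j,1}\equiv b\sum_j\{v_{j,1}\}-a\{v_0\}\pmod{p\Lambda^m}.$$
We call the right side the carry. It lies in a finite subset of $\Lambda^m$ which does not depend on $\chi$ or $p$. There is a similar carry for $u$. Let $\delta=O(1)$ be the joint entropy of the two carries. As $a$ and $b$ are invertible modulo $p$, each of $\hat v_0,\hat v_{1,1},\dots,\hat v_{d,1}$ is determined by the others and the carry, and likewise for $u$.

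The \emph{total correlation} of a tuple is the relative entropy of its law with respect to the product of its marginals. For finite-valued variables it equals the sum of their entropies minus their joint entropy. We claim that both discretized tuples have total correlation $O(\delta)$.

\textbf{The entropy estimate.} Let $\X_j$ denote the rows of the discretized star. Put
$$O:=(\hat v_0,\hat u_0),\qquad Y:=(\hat v_{1,1},\hat u_{1,-1}),\qquad J:=\sum_{j\ge2}H(\X_j\mid O)-H(\X_2,\dots,\X_d\mid O).$$
Then $J\ge0$. Since $Y$ is determined by $\X_2,\dots,\X_d$ and the carries,
\begin{align*}
H(\X_1,\dots,\X_d)&\le H(\X_2,\dots,\X_d)+\delta+H(\X_1\mid O,Y)\\
&=dH(\X_1)-(d-2)H(O)-H(O,Y)-J+\delta.
\end{align*}
Combining this with $F\ge0$ and $H(\X_1)\le kH(O)$, we obtain
\begin{equation}\label{eq:ent1}
J+H(O,Y)-\frac2kH(\X_1)\le\delta.
\end{equation}
Regroup the first row into the pairs $B_t:=(\hat u_{1,t},\hat v_{1,t+1})$, and put $I_0:=I(B_{-1};B_0)$. The tuple $(O,Y)$ is a rearrangement of $(B_{-1},B_0)$. By rotation invariance and the chain rule,
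$$H(O,Y)=2H(B_0)-I_0,\qquad H(\X_1)\le kH(B_0)-(k-1)I_0.$$
So \eqref{eq:ent1} gives $J+(1-2/k)I_0\le\delta$, whence $J\le\delta$ and $I_0\le3\delta$.

It remains to separate the two members of $B_0$. Put $Y':=(\hat v_{2,1},\dots,\hat v_{d,1})$. Conditional total correlation does not increase when a function is applied to each variable, so
\begin{equation}\label{eq:ent2}
H(Y'\mid O)\ge(d-1)H(\hat v_{1,1}\mid O)-J.
\end{equation}
Both $I(\hat v_0;\hat u_0)$ and $I(\hat v_0;\hat v_{1,1}\mid\hat u_0)$ are at most $I_0$. Using \eqref{eq:ent2} and subadditivity,
$$I(\hat v_0;\hat u_0,Y')=I(\hat v_0;\hat u_0)+H(Y'\mid\hat u_0)-H(Y'\mid O)\le dI_0+J.$$
Since $\hat v_0$ is determined by $\hat v_{1,1}$, $Y'$ and the carry,
$$H(\hat v_{1,1}\mid\hat u_0)\ge H(\hat v_{1,1}\mid\hat u_0,Y')\ge H(\hat v_0\mid\hat u_0,Y')-\delta\ge H(\hat v_0)-O(\delta).$$
As $\hat v_{1,1}$ and $\hat v_0$ have the same law, $I(\hat u_0;\hat v_{1,1})=O(\delta)$. The total correlation of the first tuple is $I_0+2I(\hat u_0;\hat v_{1,1})=O(\delta)$. In particular $H(\hat v_{1,1}\mid O)\ge H(\hat v_0)-O(\delta)$, and \eqref{eq:ent2} gives $H(\hat v_0,Y')\ge dH(\hat v_0)-O(\delta)$. This proves the claim.

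\textbf{Passing to the limit.} Take $\chi(x)=x_l$ and let $p\to\infty$. Then $\hat x/p\to x_l$ uniformly. Relative entropy is lower semicontinuous under weak convergence, so the $l$-th coordinates of either tuple have total correlation $O(1)$, uniformly in $l$. Along $l=1!,2!,\dots$ these coordinates give increasing $\sigma$-algebras which generate the Borel sets. Hence both original tuples have finite total correlation, and this implies absolute continuity.

In the purely atomic case, let $S$ be a finite set of atoms of total mass at least $1-\ep$. Choose a $\Q(\ii)$-linear map $\psi:\Sol\to\Q(\ii)$ which sends $S$ injectively into $\Lambda$. Take $\chi=\psi/p\bmod\Lambda$, with $p$ so large that $x\mapsto\hat x$ is injective on $S$. Then $\{x\}=0$ on $S$, so the carry vanishes with probability $1-O(\ep)$. Thus $\delta\to0$ as $\ep\to0$. Independence now follows from the claim and Pinsker's inequality.
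\end{proof}

\begin{lemma}[No atoms]\label{lem:atom}
In a null star of width one, if the law of $v_0$ has an atom, then $v_0=0$ almost surely.
\end{lemma}

\begin{proof}
We may replace $u$ by $0$. Let $\mu$ be the law of $v_0$, let $\mathcal A$ be its set of atoms, and put $w:=\sum_{j\ge2}v_{j,1}$. Then $v_{1,1}=zv_0-w$. If $v_0$ were independent of $w$, the event $\{v_0\notin\mathcal A,\ zv_0-w\in\mathcal A\}$ would be null. By Lemma \ref{lem:indep} it is null in any case. Since $v_0$ and $v_{1,1}$ have the same law, the events $\{v_0\in\mathcal A\}$ and $\{v_{1,1}\in\mathcal A\}$ agree almost surely. By (a), the indicator of $\mathcal A$ takes a single value on the whole star. If $h$ is its entropy, (b) gives $(1-d(1-1/k))h\ge0$. Hence $h=0$ and $\mu(\mathcal A)=1$.

Lemma \ref{lem:indep} now shows that $v_0,v_{2,1},\dots,v_{d,1}$ are independent. Let $S$ be the finite set of atoms of largest mass. For $x\in S$ we have $\mu(\{x\})=\E\,\mu(\{(x+w)/z\})$. So $S+w\subset zS$ almost surely, and equality holds by counting. A finite nonempty subset of a torsion-free group is not invariant under any nonzero translation. Therefore $w$ is constant. Since $w$ is a sum of $d-1$ independent copies of $v_0$, the latter is constant too. Finally (c) gives $(d-z)v_0=0$, and $z\ne d$.
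\end{proof}

\begin{lemma}[No mass on hypersurfaces]\label{lem:hyper}
Consider a null star over $\C$ in which no nontrivial linear combination of the coordinates of $v_0$ vanishes almost surely, and likewise for $u_0$. Then $Q(v_0,v_{1,1},u_0,u_{1,-1})\ne0$ almost surely for every nonzero polynomial $Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:indep}, Fubini's theorem and symmetry, it suffices to show that the law $\mu$ of $v_0$ gives no mass to the zero set of any nonzero polynomial on $\C^m$. A linear combination of the coordinates of $v$, paired with $u=0$, is a null star of width one. So by Lemma \ref{lem:atom}, $\mu$ gives no mass to affine hyperplanes.

Suppose that $P\ne0$ has the least possible degree subject to $\mu(P=0)>0$. The translations which preserve $P$ form a complex linear subspace $\mathcal L$, which is proper because $P$ is not constant. Put $Z_w:=\{x:P(zx-w)=0\}$. Since $P(v_{1,1})=0$ with positive probability, Lemma \ref{lem:indep} shows that, for some $c>0$, the set $\{w:\mu(Z_w)\ge c\}$ has positive measure under the convolution power $\mu^{*(d-1)}$. This measure gives no mass to cosets of $\mathcal L$, so the set meets infinitely many cosets.

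Consequently there are $w,w'$ with $w-w'\notin\mathcal L$ and $\mu(Z_w\cap Z_{w'})>0$. The polynomial $P(zx-w)-P(zx-w')$ is nonzero, has smaller degree than $P$, and vanishes on this intersection. This is a contradiction.
\end{proof}

\section{Anti-concentration of polynomials in null vectors}\label{sec:anti}

We first show that $\qt(v)$ is the correct scale for a null vector.

\begin{lemma}\label{lem:tight}
Let $\sigma_n\in\cT_n$ and $v_n\in\C^n$. Suppose that $\qt(v_n)\le1$, and that $Mv_n$ (or $M^Tv_n$) vanishes at all but $o(n)$ vertices. Then the laws of $v_n(o)$, with $o$ uniform in $[n]$, are tight.
\end{lemma}

\begin{proof}
If not, there are $\delta>0$ and $t_n\to\infty$ such that, along a subsequence, $|v_n(x)|\ge t_n$ for at least $\delta n$ vertices. Let $\theta$ be uniform in the disk $|\theta|\le1/t_n$. For each such vertex, $\theta v_n(x)$ is uniform in a centered disk of radius at least $1$, so its distance from $\Lambda$ is at least $1/4$ with probability at least $c$. Fix a value $\theta_n$ for which this happens at $c\delta n$ or more vertices.

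By compactness, the stars of $\iota(\theta_nv_n)$ have a weak limit point, which is a null star. As $\theta_n\to0$ and $\qt(v_n)\le1$, its marginal has mass at least $1-\ep_0$ at $0$. The marginal also has mass at least $c\delta$ on a closed set which avoids $0$. This contradicts Lemma \ref{lem:atom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anti}]
Let $C_1$ be the constant of Lemma \ref{lem:spread}, and put $C:=DC_1+1$. Suppose that the probability in the theorem is at least $\delta>0$ along a subsequence.

On the column space of $V$ we have $\qt(v)\le\|v\|\le n^{C_1}\qt(v)$. So $\{\qt\le1\}$ is a compact neighborhood of $0$ in that space. Choose from it a basis $v^1,\dots,v^{km}$ whose determinant has the largest possible modulus. Replacing one basis vector at a time and using the homogeneity of $\qt$, we find that
\begin{equation}\label{eq:auerbach}
\qt\Big(\sum_ac_av^a\Big)\ge\max_a|c_a|\qquad(c\in\C^{km}).
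\end{equation}
The matrix of this basis is $\tilde V=VT_1$, where $T_1$ is invertible and $\|T_1\|=O(n^{C_1})$. Define $\tilde U=UT_2$ in the same way.

By Lemma \ref{lem:tight}, the stars of $(\tilde V,\tilde U)$ converge along a further subsequence to a null star over $\C$. By \eqref{eq:auerbach}, the linear combination of the coordinates of $v_0$ with coefficients $c$ has modulus at least $\max|c_a|$ with probability at least $\ep_0$. The same is true of $u_0$. Thus Lemma \ref{lem:hyper} applies to the limit.

Define $\tilde Q$ by $Q(y_1,y_2,y_3,y_4)=\tilde Q(y_1T_1,y_2T_1,y_3T_2,y_4T_2)$. Then $\|Q\|=O(n^{DC_1})\|\tilde Q\|$. With probability at least $\delta$ we therefore have
$$\big|\tilde Q\big(\tilde V(f^0),\tilde V(f^+),\tilde U(f^0),\tilde U(f^-)\big)\big|=O(\|\tilde Q\|/n).$$
Pass to a subsequence along which $\tilde Q/\|\tilde Q\|$ converges. The limit is a nonzero polynomial which vanishes at $(v_0,v_{1,1},u_0,u_{1,-1})$ with probability at least $\delta$. This contradicts Lemma \ref{lem:hyper}.
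\end{proof}

The proof of Theorem \ref{thm:lsv} is now complete.

\section{The limiting measure}\label{sec:limit}

Let $\mathsf A$ be the adjacency operator of the infinite cycle digraph whose incidence graph is the $(d,k)$-biregular tree. This is the Cayley digraph of the free product of $d$ cyclic groups of order $k$. The diagonal entry $\tau$ is a tracial state on the group von Neumann algebra. For $z\in\C$ and $\eta>0$ put $\mathsf Y:=z-\mathsf A$ and
$$\cU^\eta(z):=\tfrac12\tau\log(\mathsf Y^*\mathsf Y+\eta^2),\qquad\cU(z):=\lim_{\eta\downarrow0}\cU^\eta(z).$$
Brown's theorem \cite{Br} states that $\mu:=\frac1{2\pi}\Delta\cU$ is a compactly supported probability measure and that $\cU(z)=\int\log|z-w|\,d\mu(w)$. Identifying gradients with complex numbers, we set
$$h:=\partial_\eta\cU^\eta=\eta\,\tau\big((\mathsf Y^*\mathsf Y+\eta^2)^{-1}\big),\qquad\gamma:=\nabla\cU^\eta=\tau\big(\mathsf Y(\mathsf Y^*\mathsf Y+\eta^2)^{-1}\big).$$

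\begin{theorem}\label{thm:brown}
The functions $h$ and $\gamma$ are bounded uniformly in $z$ and $\eta$, so that $\cU$ is Lipschitz. Moreover $\overline\cD\subset\Pi$, and $\mu$ has density $\rho$ and support $\overline\cD$.
\end{theorem}

\subsection{The functions $\Psi$ and $W$}
The arithmetic-geometric mean inequality, applied to the equation for $R$, gives $(d-1)(k-1)R^{-k}<1$. For $|\alpha|,|\alpha'|\ge R$ we have
$$|\alpha^{1-k}-\alpha'^{\,1-k}|\le(k-1)R^{-k}|\alpha-\alpha'|.$$
Hence $\Psi$ is injective on $\{|\alpha|\ge R\}$. The hypotrochoid is thus a smooth Jordan curve, and it winds once positively around $0$. The image of $\{|\alpha|>R\}$ is connected, unbounded and disjoint from the curve, so it avoids $\overline\cD$.

The problem \eqref{eq:W} is strictly convex, and its three real constraints are independent. By the implicit function theorem, $W$ is real analytic on $\Pi$. A feasible point $(x_j)$ is the minimizer exactly when
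\begin{equation}\label{eq:lagrange}
\frac1{kx_j}=c-\Re(\bar\lambda\omega^j)\qquad(1\le j\le k)
\end{equation}
for some $c\in\R$ and $\lambda\in\C$, and in that case $\nabla W(z)=\lambda$. On $\Pi$ define
$$\Gamma(z):=\frac d2\nabla W(z)-\frac z{d^2-|z|^2}.$$
Then $\rho=\frac1{2\pi}\operatorname{div}\Gamma$ on $\cD$.

\subsection{Identities for a single cycle}
Let $\alpha\in\C$ and $\beta\ge0$ be such that all the numbers $D_j:=|\alpha-\omega^j|^2+\beta^2$ are positive. Define
\begin{gather*}
p:=\frac1k\sum_j\frac1{D_j},\qquad w_j:=\frac1{kpD_j},\qquad\zeta:=\sum_jw_j\omega^j,\\
\theta:=p(1-|\zeta|^2),\qquad g:=\frac1k\sum_j\frac{\alpha-\omega^j}{D_j}=p(\alpha-\zeta).
\end{gather*}
The $w_j$ sum to $1$, and $1/p=\sum w_jD_j=\beta^2+|\alpha-\zeta|^2+1-|\zeta|^2$. Hence
\begin{equation}\label{eq:nu}
\nu:=\beta^2p^2+|g|^2=p(1-\theta).
\end{equation}

\begin{lemma}\label{lem:cycle}
When $\nu>0$, put $z_\ast:=d\alpha-(d-1)g/\nu$.
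\begin{enumerate}[(i)]
\item If $\theta=1/d$, then $z_\ast\in\Pi$ and $g=\Gamma(z_\ast)$.
\item If $\beta=0$, then $\bar g=\alpha^{k-1}/(\alpha^k-1)$. If also $\alpha\ne0$, then $z_\ast=\Psi(\alpha)$, and $1/d-\theta$ has the same sign as $|\alpha|-R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:nu}, $z_\ast=d\zeta\in\Pi$. The point $x_j:=dw_j$ is feasible for $z_\ast$, and satisfies \eqref{eq:lagrange} with $\lambda=2p\alpha/d$. So $p\alpha=\frac d2\nabla W(z_\ast)$. The condition $\theta=1/d$ gives $p\zeta=z_\ast/(d^2-|z_\ast|^2)$.

(ii) We have $(\alpha-\omega^j)^{-1}=(\alpha^k-1)^{-1}\sum_{l=0}^{k-1}\alpha^{k-1-l}\omega^{jl}$. Averaging over $j$ gives the formula for $\bar g$. Since $\nu=|g|^2$, we get $z_\ast=d\alpha-(d-1)/\bar g=\Psi(\alpha)$. By Parseval's identity,
$$\frac1{1-\theta}=\frac p{|g|^2}=\sum_{l=0}^{k-1}|\alpha|^{-2l}.$$
The right side decreases in $|\alpha|$ and equals $d/(d-1)$ at $|\alpha|=R$.
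\end{proof}

Both parts apply when $\beta=0$ and $|\alpha|=R$. So the hypotrochoid lies in the convex set $\Pi$, whence $\overline\cD\subset\Pi$, and
\begin{equation}\label{eq:boundary}
\overline{\Gamma(\Psi(\alpha))}=\frac{\alpha^{k-1}}{\alpha^k-1}\qquad(|\alpha|=R).
\end{equation}

\subsection{Proof of Theorem \ref{thm:brown}}
\textbf{The self-consistent equations.} We begin with the cavity equations of \cite{MNB,BMN}, which hold exactly on the infinite digraph when $\eta>0$. Write
$$[b,a]:=\begin{pmatrix}b&a\\-\bar a&b\end{pmatrix},\qquad\mathsf T:=\begin{pmatrix}\eta&\mathsf Y\\-\mathsf Y^*&\eta\end{pmatrix}.$$
Regard $\mathsf T$ as a matrix of $2\times2$ blocks indexed by vertices. It equals $\eta$ plus a skew-adjoint operator, so all its principal submatrices are invertible. The diagonal blocks of $\mathsf T$ are $[\eta,z]$, and those of $\mathsf T^{-1}$ are $[h,-\gamma]$.

Deleting a vertex leaves $d$ isomorphic branches. By the Schur complement formula,
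$$\frac{[h,\gamma]}{h^2+|\gamma|^2}=[h,-\gamma]^{-1}=[\eta,z]-d\Sigma,$$
where $\Sigma$ is the contribution of one branch. Thus $[\eta,z]-(d-1)\Sigma=[\beta,\alpha]$, where
\begin{equation}\label{eq:cavity}
d\beta=\eta+\frac{(d-1)h}{h^2+|\gamma|^2},\qquad d\alpha=z+\frac{(d-1)\gamma}{h^2+|\gamma|^2}.
\end{equation}
In particular $\beta>0$.

Deleting a whole cycle leaves $d-1$ branches at each of its vertices. The Schur complement on the cycle therefore has the same form as $\mathsf T$, with $\eta$ replaced by $\beta$ and $\mathsf Y$ by $\alpha$ minus a cyclic shift. Its inverse has diagonal blocks $[\beta p,-g]$. So $h=\beta p$ and $\gamma=g$. By \eqref{eq:nu} and \eqref{eq:cavity},
\begin{equation}\label{eq:kappa}
\kappa:=\frac\eta\beta=d-\frac{d-1}{1-\theta},\qquad z=z_\ast=\kappa\alpha+(d-\kappa)\zeta.
\end{equation}
Since $\nu>0$ and $\kappa>0$, we have $\theta<1/d$.

\textbf{Uniform bounds.} Suppose that $p\to\infty$ along a sequence of pairs $(z,\eta)$. Along a subsequence, $(\alpha,\beta)\to(\omega^l,0)$ and $w_l\to1$ for some $l$. Since $1-|\zeta|^2=\sum_{j<j'}w_jw_{j'}|\omega^j-\omega^{j'}|^2$,
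$$\theta\ge w_l\sum_{j\ne l}\frac{|\omega^j-\omega^l|^2}{kD_j}\longrightarrow\frac{k-1}k>\frac1d,$$
a contradiction. So $p$ is bounded, and hence so is $h^2+|\gamma|^2=\nu\le p$.

\textbf{The density.} Fix $z\in\cD$ and let $\eta\to0$. The pair $(\alpha,\beta)$ stays bounded. Otherwise $p,\theta\to0$ and $\kappa\to1$ along a subsequence, and then \eqref{eq:kappa} bounds both $\beta$ and $\alpha$.

At any limit point all $D_j$ are positive, because $p$ is bounded. There we also have $\theta\le1/d$, $\nu>0$ and $z_\ast=z$. If $\theta<1/d$, then \eqref{eq:kappa} forces $\beta=0$. Lemma \ref{lem:cycle}(ii) then gives $\alpha\ne0$ and $z=\Psi(\alpha)$ with $|\alpha|>R$, which is impossible for $z\in\cD$. So $\theta=1/d$ at every limit point, and $\gamma\to\Gamma(z)$ by Lemma \ref{lem:cycle}(i). By bounded convergence $\nabla\cU=\Gamma$ on $\cD$, so $\mu$ has density $\rho$ there.

\textbf{The support.} By the divergence theorem and \eqref{eq:boundary},
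$$\mu(\cD)=\frac1{2\pi}\Im\oint_{\partial\cD}\overline{\Gamma(z)}\,dz=\frac1{2\pi}\Im\oint_{|\alpha|=R}\frac{\alpha^{k-1}\Psi'(\alpha)}{\alpha^k-1}\,d\alpha=1.$$
Here the last integrand is holomorphic for $|\alpha|\ge R$ and is asymptotic to $1/\alpha$ at infinity. So $\mu$ has no mass outside $\cD$. Finally, $\rho$ is real analytic and not identically zero on the connected set $\cD$, so the support is all of $\overline\cD$. \qed

\section{Proof of the hypotrochoidic law, Theorem \ref{thm:main}}\label{sec:proof}

We use Girko's Hermitization; see \cite{BC} for a survey. For $z\in\C$ let $s_j$ be the singular values of $M=A_n-zI$. For $\eta\ge0$ put
$$\cU_n^\eta(z):=\frac1{2n}\sum_j\log(s_j^2+\eta^2),\qquad\text{so that}\qquad\cU_n^0(z)=\int\log|z-w|\,d\mu_{A_n}(w).$$
By (T3) and polynomial approximation, along every sequence $\sigma_n\in\cT_n$,
\begin{equation}\label{eq:local}
\cU_n^\eta(z)\to\cU^\eta(z)\qquad\text{for all }z\in\C\text{ and }\eta>0.
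\end{equation}

\subsection{Small singular values}
The next estimate comes from the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. We carry out their argument for our model in the appendix.

\begin{lemma}\label{lem:poly}
For every real polynomial $f$ of degree at most $q$, where $q\ge1$,
$$\Big|\E\frac1n\tr f(M^*M)-\tau f(\mathsf Y^*\mathsf Y)\Big|\le\frac{Cq^4}n\sup_{[0,L^2]}|f|.$$
\end{lemma}

\begin{lemma}\label{lem:potential}
For $z\in\Q(\ii)\setminus\Z[\ii]$, we have $\cU_n^0(z)\to\cU(z)$ in probability.
\end{lemma}

\begin{proof}
Let $\eta_n:=n^{-1/13}\le\eta\le1$ and $B:=L^2+1$. On $[0,L^2]$,
$$\frac{\eta^2}{t+\eta^2}=\frac{\eta^2}B\sum_{l\ge0}\Big(1-\frac{t+\eta^2}B\Big)^l.$$
Truncation at degree $\lceil\eta^{-3}\rceil$ gives a polynomial bounded by $1$, with error at most $e^{-1/(B\eta)}$. Lemma \ref{lem:poly} and the bound on $h$ in Theorem \ref{thm:brown} yield
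\begin{equation}\label{eq:wegner}
\E\frac1n\sum_j\frac{\eta^2}{s_j^2+\eta^2}\le C\eta+\frac{C}{n\eta^{12}}+e^{-1/(B\eta)}=O(\eta).
\end{equation}
The left side equals $\eta\,\E\,\partial_\eta\cU_n^\eta$. Integrating, we get $\E|\cU_n^\eta-\cU_n^{\eta_n}|=O(\eta)$.

By Theorem \ref{thm:lsv}, $s_n\ge n^{-C}$ with probability $1-o(1)$. On this event
$$0\le\cU_n^{\eta_n}-\cU_n^0=\frac1{2n}\sum_j\log\Big(1+\frac{\eta_n^2}{s_j^2}\Big)\le\frac{C\log n}n\sum_j\frac{\eta_n^2}{s_j^2+\eta_n^2}.$$
The right side tends to $0$ in probability by \eqref{eq:wegner}. Now apply \eqref{eq:local} with $\eta$ fixed, and then let $\eta\to0$.
\end{proof}

\subsection{Conclusion}
Given any subsequence, choose a further one along which, almost surely, $\sigma_n\in\cT_n$ for all large $n$ and $\cU_n^0(z)\to\cU(z)$ for every $z$ in the countable set $\Q(\ii)\setminus\Z[\ii]$. Fix such an outcome.

The measures $\mu_{A_n}$ are supported in the disk $|w|\le d$. Let $\mu'$ be a weak limit point, and let $\cU'(z):=\int\log|z-w|\,d\mu'(w)$. Along the corresponding subsequence, $\cU_n^0\to\cU'$ in $L^1_{\mathrm{loc}}$. Since $\cU_n^0\le\cU_n^\eta$, \eqref{eq:local} gives $\cU'\le\cU$ almost everywhere.

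In the other direction, $w\mapsto\log|z-w|$ is upper semicontinuous. Hence $\cU'(z)\ge\limsup\cU_n^0(z)=\cU(z)$ on a dense set of points $z$. As $\cU'$ is upper semicontinuous and $\cU$ is continuous, $\cU'\ge\cU$ everywhere.

Taking Laplacians gives $\mu'=\mu$, and $\mu=\mu_{d,k}$ by Theorem \ref{thm:brown}. Since the initial subsequence was arbitrary, $\mu_{A_n}\to\mu_{d,k}$ in probability. \qed

\appendix

\section{Proof of Lemma \ref{lem:poly}}

We may assume that $\sup_{[0,L^2]}|f|=1$. By symmetry,
$$a_n:=\E\frac1n\tr f(M^*M)=\E f(M^*M)_{11},$$
and $|a_n|\le1$. Put $D:=2kq$ and $y:=1/(dn)$, and suppose that $dn>D$.

Expand $f(M^*M)$ into words of length at most $2q$ in $A_n$ and $A_n^T$. The $(1,1)$ entry of a word counts closed walks from the vertex $1$. At each step, such a walk selects one of the $d$ half-edges at the current vertex and applies $\sigma$ or $\sigma^{-1}$, as the word prescribes. Fix the selections and follow the walk, revealing a whole cycle of $\sigma$ when it is first used.

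Suppose that $j$ half-edges have been placed in cycles and $s$ vertices have been seen. The next revealed half-edge is a specified unused one at an old vertex with probability $y/(1-jy)$. It lies at a new vertex, with a specified index in $[d]$, with probability $(1/d-sy)/(1-jy)$. The values of $j$ in one exploration are distinct and at most $D$. Summing over all patterns, we obtain
$$a_n=\frac{P(y)}{\prod_{j=1}^D(1-jy)},$$
where $P$ is a real polynomial of degree at most $D$ which does not depend on $n$. At $y=0$ only the patterns in which every revealed vertex is new survive. So $P(0)=\tau f(\mathsf Y^*\mathsf Y)$.

It follows that $|P(1/l)|\le1$ for every multiple $l>D$ of $dk$. Put $l_0:=4dkD^2$. Every point of $[0,1/l_0]$ is within $dk/l_0^2$ of such a point $1/l$ in this interval. On the same interval, Markov's inequality for polynomials gives $\sup|P'|\le2D^2l_0\sup|P|$. Therefore $\sup|P|\le1+\frac12\sup|P|$, and so $\sup|P'|\le16dkD^4$.

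If $dn\ge l_0$, then
$$|a_n-P(0)|\le|a_n|\Big(1-\prod_{j=1}^D(1-jy)\Big)+|P(y)-P(0)|\le(D^2+16dkD^4)\,y.$$
If $dn<l_0$, the trivial bound $2$ suffices. \qed

\end{document}
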